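\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lem}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\mathsf T}
\newcommand{\Leb}{\mathcal L}

\begin{document}

\title[Diophantine Exponents for All Weights at Once]{The Joint Spectrum of Ordinary Diophantine Exponents for All Weights at Once}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{11J13, 11J83, 11H60}

\begin{abstract}
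We find all the relations between the ordinary Diophantine exponents of a real matrix and of its transpose, when every system of weights is considered at the same time. We also compute the Hausdorff dimension of every joint level set. As applications, we determine the joint spectrum of the classical and the multiplicative exponent of a matrix, the joint spectrum of the exponents of all subvectors of a vector, and the ways in which the exponent of a linear form can depend on the weights.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $A$ be a real $m\times n$ matrix with rows $A_1,\dots,A_m$, and let $\|\cdot\|$ denote the distance to the nearest integer. The \emph{Diophantine exponent} $\omega(A)$ and the \emph{multiplicative exponent} $\omega^\times(A)$ are the suprema of the numbers $v$ and $w$ for which the inequalities
$$\max_i\|A_iq\|\le\Big(\max_j|q_j|\Big)^{-v}\qquad\text{and}\qquad\prod_i\|A_iq\|\le\prod_j\max\{1,|q_j|\}^{-w},$$
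respectively, have infinitely many solutions $q\in\Z^n$. Given weights $s_1,\dots,s_n>0$ and $t_1,\dots,t_m\ge0$, with $t\ne0$, the \emph{weighted exponent} $\omega_{s,t}(A)$ is the supremum of the numbers $v$ for which the system
$$|q_j|\le X^{s_j}\quad(1\le j\le n),\qquad \|A_iq\|\le X^{-vt_i}\quad(1\le i\le m)$$
has a non-zero integer solution for arbitrarily large $X$. Such exponents are called \emph{ordinary}, as opposed to the uniform exponents, which require solutions for all large $X$. The \emph{spectrum problem} for a family of exponents asks which values they can take simultaneously. Its prototype is the following result from \cite{Khi26,Jar36}.

\begin{theorem}[Khintchine--Jarn\'ik]\label{thm:KJ}
For every column vector $x\in\R^m$ with $m\ge2$ one has
$$\frac{\omega(x^\tr)}{(m-1)\omega(x^\tr)+m}\le\omega(x)\le\frac{\omega(x^\tr)-m+1}{m},$$
and neither inequality can be improved.
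\end{theorem}

Laurent \cite{Lau09} added the uniform exponents to this picture for $m=2$. For equal weights, spectrum problems have since been reduced to combinatorial ones by the parametric geometry of numbers of Schmidt and Summerer \cite{SS13} and Roy \cite{Roy15}. The variational principle of Das, Fishman, Simmons and Urba\'nski \cite{DFSU24} extends this theory to matrices and to Hausdorff dimensions. For a single system of weights, the dimension of the well-approximable set was found by Bovey and Dodson \cite{BD86} for equal weights and by Rynne \cite{Ryn98} for $n=1$. The corresponding sets of exact order were treated recently by Bandi and de Saxc\'e \cite{BdS23}, Bandi and Fregoli \cite{BF26}, and He, Li and Wang \cite{HLW26}.

Much less is known when several systems of weights are involved. This is already the case for $\omega^\times$, which depends on all of them; we refer to the surveys \cite{Bug09,Ger22} for the known inequalities. The difficulty is that there is no analogue of Roy's theorem with several parameters. German raises the problem of finding one in \cite{Ger20}. Roy \cite[Section 1]{Roy26} calls it the main open problem of the multi-parametric theory, and points to spectra of exponents as its application.

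In this paper we solve the spectrum problem for the family of all the ordinary exponents defined above, for $A$ and $A^\tr$ together. We do not treat uniform exponents or intermediate successive minima, and so we do not obtain the full description asked for by German and Roy.

For a vector $x$ we write $|x|:=\sum_i|x_i|$, and $\max x$ and $\min x$ for its largest and smallest entries. Inequalities between vectors, as well as the positive part $x_+$, are understood entrywise, and $\one:=(1,\dots,1)$. Put $P:=[0,\infty)^n\times[0,\infty)^m$ and $P^*:=[0,\infty)^m\times[0,\infty)^n$. By a \emph{cone} we mean a set invariant under positive dilations, not necessarily convex.

Let $C(A)$ be the set of $(s,t)\in P$ such that, for every $\varepsilon>0$, the system
\begin{equation}\label{eq:system}
|q_j|\le X^{s_j+\varepsilon}\quad(1\le j\le n),\qquad\|A_iq\|\le X^{-t_i+\varepsilon}\quad(1\le i\le m)
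\end{equation}
has a non-zero integer solution for arbitrarily large $X$. This is a closed cone in $P$, and likewise $C(A^\tr)$ is a closed cone in $P^*$. It records all the exponents above: one has $\omega=\omega_{\one,\one}$ and
\begin{equation}\label{eq:dictionary}
\omega_{s,t}(A)=\sup\{v:(s,vt)\in C(A)\},\qquad\omega^\times(A)=\sup_{(s,t)\in C(A)\setminus\{0\}}\frac{|t|}{|s|}.
\end{equation}
The first formula is immediate, and the second is checked in Section \ref{sec:reduction}. The problem is therefore to describe the pairs $(C(A),C(A^\tr))$.

We call $\{(s,t)\in P:|t|\le|s|\}$ the \emph{Dirichlet cone}. For two points of $P$ we write $(s,t)\to(s',t')$ if there is $\kappa\ge0$ with
\begin{equation}\label{eq:mult}
s'\ge s+\kappa\one\qquad\text{and}\qquad\sum_{i=1}^m\big(t_i'-(t_i-\kappa)_+\big)_+\le\kappa.
\end{equation}
For $(s,t)\in P$ and $(a,b)\in P^*$ we write $(s,t)\leadsto(a,b)$ if there is $\lambda\in[0,\max t]$ with
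\begin{equation}\label{eq:transf}
\sum_{j=1}^n\max\{b_j,s_j+\lambda\}\le\lambda+\sum_{i=1}^m\min\{a_i,(t_i-\lambda)_+\}.
\end{equation}
Finally, we set
$$c(s,t):=\sup_{r>0}\frac{\big(\sum_i\min\{t_i,r\}-|s|\big)_+}{r+\max s}.$$
We use the same notions on $P^*$, with $m$ and $n$ exchanged. A pair of closed cones $C\subset P$, $C^*\subset P^*$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] each cone contains the corresponding Dirichlet cone;
\item[(A2)] whenever $z$ lies in one cone and $z\to z'$, the point $z'$ lies in the same cone;
\item[(A3)] whenever $z$ lies in one cone and $z\leadsto z'$, the point $z'$ lies in the other cone.
\end{enumerate}
Throughout, $\dim$ stands for Hausdorff dimension. The main result is the following.

\begin{theorem}\label{thm:main}
Let $m,n\ge1$, $C\subset P$ and $C^*\subset P^*$. There is a real $m\times n$ matrix $A$ with $C(A)=C$ and $C(A^\tr)=C^*$ if and only if $(C,C^*)$ is admissible. In that case
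$$\dim\big\{A:C(A)=C,\ C(A^\tr)=C^*\big\}=mn-\max\Big\{\sup_{C}c,\ \sup_{C^*}c\Big\}.$$
\end{theorem}

We give three explicit applications. The first concerns the pair $(\omega,\omega^\times)$. For $v>0$ and $1\le j\le m$, put
$$\tau_j=\tau_j(v):=\frac{jv}{1-(j-1)v}\quad\text{if }(j-1)v<1,\qquad\tau_j:=\infty\quad\text{otherwise}.$$

\begin{theorem}\label{thm:mult}
Let $v,w\in\R$. There is an $m\times n$ matrix with $\omega(A)=v$ and $\omega^\times(A)=w$ if and only if $1\le mv/n\le w$ and, in addition,
$$w\le v\quad\text{if }m=1,\qquad\qquad w\le\tau_1(v)+\dots+\tau_m(v)\quad\text{if }n=1.$$
The set of these matrices then has dimension
$$mn-\max\Big\{\frac{mv-n}{1+v},\ c_w\Big\}.$$
Here $c_w:=(w-1)/(w+1)$ if $n\ge2$. If $n=1$, then $c_w:=c(1,t^w)$, where
$$t^w_j:=\min\{\tau_j,\ (w-\tau_{j+1}-\dots-\tau_m)_+\}\qquad(1\le j\le m).$$
\end{theorem}

For instance, a vector $x\in\R^m$ that is not very well approximable, meaning that $\omega(x)=1/m$, satisfies
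$$\omega^\times(x)\le(m+1)\Big(1+\frac12+\dots+\frac1m\Big)-m,$$
and this bound is attained. For $m=2$ it equals $5/2$.

Next, for $x\in\R^m$ and a non-empty set $S\subset\{1,\dots,m\}$, let $x_S$ be the column vector $(x_i)_{i\in S}$. Going-up inequalities between the exponents of such subvectors were studied by Schleischitz \cite[Section 4]{Sch20}. We obtain a complete list of relations.

\begin{theorem}\label{thm:sub}
Let $v_S$, for $\emptyset\ne S\subset\{1,\dots,m\}$, be real numbers. There is $x\in\R^m$ with $\omega(x_S)=v_S$ for all $S$ if and only if
$$v_S\ge v_T\ge\frac1{\#T}\qquad\text{and}\qquad1+\frac1{v_T}\le\big(1+\#(T\setminus S)\big)\Big(1+\frac1{v_S}\Big)$$
whenever $\emptyset\ne S\subset T$. The set of these vectors has dimension $m-\max_S(v_S\,\#S-1)/(1+v_S)$.
\end{theorem}

The last application involves a continuum of exponents.

\begin{theorem}\label{thm:form}
Let $\Sigma:=\{s\in(0,\infty)^n:|s|=1\}$ and $f:\Sigma\to[1,\infty)$. There is a $1\times n$ matrix $A$ with $\omega_{s,1}(A)=f(s)$ for all $s\in\Sigma$ if and only if
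$$f(u)\le f(s)\max_j\frac{u_j}{s_j}\qquad\text{for all }s,u\in\Sigma.$$
The set of these matrices has dimension $n-\sup_{s\in\Sigma}(f(s)-1)/(f(s)+\max s)$.
\end{theorem}

\begin{rmk}\label{rmk:semi}
Take any finite family of exponents of the form $\omega_{s,t}$ or $\omega^\times$, each applied to $A$ or to $A^\tr$. The set of tuples of finite values that this family takes is semialgebraic. We prove this at the end of Section \ref{sec:appl}.
\end{rmk}

The necessity of (A1)--(A3) comes from the box principle and from Mahler's transference argument \cite{Mah39}. For the converse we impose one good approximation and choose the matrix at random subject to it. A first moment estimate shows that, with high probability, the only other good approximations are those forced by \eqref{eq:mult} and \eqref{eq:transf}. This estimate is uniform in the ratio of the two scales involved. We can therefore impose different approximations at widely separated scales, and we never need to follow the successive minima.

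Some ingredients have appeared before. Products of densities averaged over primes at sparse scales go back to Kaufman \cite{Kau81}. Averaging over prime denominators in order to discard unwanted approximations is used, for equal weights, in \cite{HLW26}. Our local estimates are made on the fibres obtained by freezing all columns but one; coordinate fibres were used for sets of exact order in \cite{Fre23,HLW26}.

\section{Reduction to a Realisation Problem}\label{sec:reduction}

We write $d:=mn$ and identify the space of matrices with $\R^d$. Every statement about $A$ and $P$ below has a counterpart for $A^\tr$ and $P^*$, obtained by exchanging $m$ and $n$.

Let us first check the second formula in \eqref{eq:dictionary}. If $\|A_iq\|=0$ for some $i$ and some $q\ne0$, then both sides are infinite. Assume that this does not happen. If the multiplicative inequality with exponent $w$ has infinitely many solutions, then the points
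$$\big((\log\max\{1,|q_j|\})_j,\ (-\log\|A_iq\|)_i\big)\in P$$
tend to infinity. Any limit direction is a non-zero point $(s,t)\in C(A)$ with $|t|\ge w|s|$. Conversely, let $(s,t)\in C(A)$ satisfy $|t|>w|s|$, with $w>0$. For small $\varepsilon$, the solutions of \eqref{eq:system} satisfy the multiplicative inequality. There are infinitely many of them, because $\prod_i\|A_iq\|$ is non-zero and tends to zero.

\begin{lem}\label{lem:nec}
For every $A$, the pair $(C(A),C(A^\tr))$ is admissible.
\end{lem}

\begin{proof}
Condition (A1) follows from Minkowski's theorem on linear forms. For the other two conditions, let $(s,t)\in C(A)$ and let $q\ne0$ solve \eqref{eq:system}, with $\varepsilon$ small and $X$ large.

Assume \eqref{eq:mult}. Put $u_i:=(t_i'-(t_i-\kappa)_+)_+$ and $N:=\lceil2^mX^\kappa\rceil$. The $N+1$ points $kAq\bmod\Z^m$, for $0\le k\le N$, lie in a product of arcs whose lengths are at most
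$$\min\{1,NX^{-t_i+\varepsilon}\}\ll X^{-(t_i-\kappa)_++\varepsilon}.$$
Cut the $i$-th arc into $\lceil X^{u_i}\rceil$ equal parts. This gives at most $N$ cells, so two of the points share a cell. Their difference yields $1\le k\le N$ with $\|A_i(kq)\|\ll X^{-t_i'+\varepsilon}$ for all $i$. Also $|kq_j|\ll X^{s_j'+\varepsilon}$ for all $j$. Hence $(s',t')\in C(A)$, which proves (A2).

Now assume \eqref{eq:transf}. If $\lambda=0$, then $|b|\le|a|$ and (A1) applies. Let $\lambda>0$, and put
$$I:=\{i:t_i\ge\lambda\}\ne\emptyset,\qquad\tilde a_i:=\min\{a_i,(t_i-\lambda)_+\},\qquad\tilde b_j:=\max\{b_j,s_j+\lambda\}>0.$$
Let $\Lambda\subset\R^{n+\#I}$ be the lattice of the vectors
$$\big((X^{-\tilde b_j}q'_j)_j,\ (X^{\tilde a_i}(A_iq'-p_i))_{i\in I}\big),\qquad q'\in\Z^n,\ p\in\Z^I.$$
Its covolume is $X^{|\tilde a|-|\tilde b|}\ge X^{-\lambda}$. The choice $q'=q$ gives a non-zero vector $\xi\in\Lambda$ of length $\ll X^{-\lambda+\varepsilon}$. The dual lattice $\Lambda^*$ consists of the vectors
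$$\big((X^{\tilde b_j}(A^\tr y-x)_j)_j,\ (-X^{-\tilde a_i}y_i)_{i\in I}\big),$$
where $x\in\Z^n$ and $y\in\Z^m$ is supported on $I$. The sublattice $\Lambda^*\cap\xi^\perp$ has rank $n+\#I-1\ge1$. Its covolume is at most the length of $\xi$ divided by the covolume of $\Lambda$, which is $\ll X^\varepsilon$. By Minkowski's theorem, it contains a non-zero vector of length $\ll X^\varepsilon$. If $\varepsilon<\lambda$ and $X$ is large, this vector must have $y\ne0$. It satisfies $|y_i|\ll X^{a_i+\varepsilon}$ and $\|(A^\tr y)_j\|\ll X^{-b_j+\varepsilon}$ for all $i$ and $j$. Hence $(a,b)\in C(A^\tr)$, which proves (A3).
\end{proof}

For $q\in\Z^n\setminus\{0\}$, $\delta\in(0,\infty)^m$, $z=(s,t)\in P$ and $Y\ge2$, we define
\begin{align*}
R(q,\delta)&:=\{A:\|A_iq\|\le\delta_i\text{ for all }i\},\\
U(z,Y)&:=\{A:\text{some }q\in\Z^n\setminus\{0\}\text{ has }|q_j|\le Y^{s_j}\text{ and }\|A_iq\|<Y^{-t_i}\text{ for all }i,j\}.
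\end{align*}
The sets $R^*(y,\eta)$ and $U^*(z,Y)$, for $z\in P^*$, are defined by imposing the corresponding conditions on $A^\tr$. The sets $U$ and $U^*$ are open. We write $\Pi(\delta)$ for the product of the entries of $\delta$.

\begin{lem}\label{lem:discrete}
Let $z\in C(A)$. Every neighbourhood of $z$ in $P$ contains a rational point $z'$ such that $A\in U(z',2^l)$ for infinitely many $l$.
\end{lem}

\begin{proof}
Choose $s_j'>s_j$ for all $j$. Choose $t_i'<t_i$ if $t_i>0$, and $t'_i=0$ otherwise. If $\varepsilon$ is small, $X$ is large and \eqref{eq:system} has a non-zero solution, then $A\in U(z',2^l)$ for $X\le2^l<2X$.
\end{proof}

\begin{lem}\label{lem:upper}
For $0\le\gamma\le d$ one has $\dim\{A:\sup_{C(A)}c\ge\gamma\}\le d-\gamma$.
\end{lem}

\begin{proof}
The function $c$ is lower semicontinuous, being a supremum of continuous functions. By Lemma \ref{lem:discrete}, it suffices to show that $\limsup_lU(z,2^l)$ has dimension at most $d-c(z)$ for each $z=(s,t)$. By periodicity we may work in the unit cube.

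Fix $r>0$, and put $Y=2^l$, $\rho:=Y^{-r-\max s}$ and $\delta_i':=Y^{-\min\{t_i,r\}}$. A cube of side $\rho$ that meets $U(z,Y)$ is contained in $R(q,(n+1)\delta')$ for one of $O(Y^{|s|})$ vectors $q$. Each of these sets has measure $\ll\Pi(\delta')$ in $[-1,2]^d$. Therefore the part of $U(z,Y)$ in the unit cube is covered by
$$\ll\rho^{-d}\,Y^{|s|-\sum_i\min\{t_i,r\}}$$
grid cubes of side $\rho$. Summing over $l$ and optimising over $r$ gives the claim.
\end{proof}

Let $E\subset P$ and $E^*\subset P^*$ be sets, not both empty. Let $D$ be the closure of the union of the Dirichlet cone with the two sets
$$\{z':\theta z\to z'\text{ for some }z\in E,\ \theta>0\},\qquad\{z':\theta z\leadsto z'\text{ for some }z\in E^*,\ \theta>0\}.$$
Define $D^*\subset P^*$ symmetrically. We call $(D,D^*)$ the pair \emph{generated} by $(E,E^*)$. Note that $E\subset D$ and $E^*\subset D^*$, and that the relations are applied only once.

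\begin{prop}\label{prop:real}
Let $(D,D^*)$ be generated by $(E,E^*)$, and let $\gamma$ be the supremum of $c$ over $E$ and $E^*$. The set of matrices with $C(A)=D$ and $C(A^\tr)=D^*$ is non-empty and has dimension $d-\gamma$.
\end{prop}

An admissible pair generates itself. Thus Theorem \ref{thm:main} follows from Lemma \ref{lem:nec} and Proposition \ref{prop:real}, which we prove in Section \ref{sec:proof}.

\section{Matrices with One Prescribed Approximation}\label{sec:one}

Let $K:=[1/4,3/4]^d$ and let $\Leb$ be Lebesgue measure restricted to $K$. From now on all integrals are taken with respect to $\Leb$. For $l\ge2$, let $\mathcal B_l$ be the family of dyadic cubes of side $2^{-l}$ that tile $K$. We write $\T:=\R/\Z$.

We will use the following fact. If $J$ is an interval of length $\rho$, $k$ is a non-zero integer and $\xi\in\R$, then
\begin{equation}\label{eq:interval}
\{x\in J:\|kx+\xi\|\le\delta\}\quad\text{has measure at most}\quad2\delta(\rho+1/|k|).
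\end{equation}
Part (i) of the next lemma is classical; compare \cite{DS41}.

\begin{lem}\label{lem:overlap}
Let the entries of $q\in\Z^n$ be pairwise distinct primes. Let $\delta,\delta'\in(0,\infty)^m$ and $\eta\in(0,\infty)^n$. The following estimates hold, with constants depending only on $m$ and $n$.
\begin{enumerate}
\item[(i)] If $q'\in\Z^n\setminus\Z q$, then $\Leb(R(q,\delta)\cap R(q',\delta'))\ll\Pi(\delta)\Pi(\delta')$.
\item[(ii)] If $k\in\Z\setminus\{0\}$, then
$$\Leb(R(q,\delta)\cap R(kq,\delta'))\ll\Pi(\delta)\prod_i\min\Big\{1,\frac{\delta_i'}{\min\{1,|k|\delta_i\}}\Big\}.$$
\item[(iii)] Let $y\in\Z^m\setminus\{0\}$. Let $h(y)$ be the greatest common divisor of all the entries of $q$ and $y$, and let $\Delta$ be the largest of the numbers $|y_i|\delta_i$ and $q_j\eta_j$. Then
$$\Leb(R(q,\delta)\cap R^*(y,\eta))\ll\Pi(\delta)\Pi(\eta)\big(1+h(y)/\Delta\big).$$
\end{enumerate}
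\end{lem}

\begin{proof}
(i) If $n\ge2$, then $q$ is primitive, so $q$ and $q'$ are linearly independent. The homomorphism $A\mapsto(Aq,Aq')$ from $\T^d$ to $\T^{2m}$ is then onto and preserves Haar measure, which gives the bound.

Let $n=1$. We may treat each coordinate $x\in[1/4,3/4]$ separately and assume that $q'>0$. We may also assume that $\delta,\delta'<1/4$, since the bound is trivial otherwise. Suppose that $|qx-p|\le\delta$ and $|q'x-p'|\le\delta'$. Then $0<p<q$. As the prime $q$ does not divide $q'$, the integer $pq'-p'q$ is non-zero and determines $(p,p')$. Its absolute value is at most $q'\delta+q\delta'$. The measure in question is thus at most
$$2(q'\delta+q\delta')\cdot2\min\{\delta/q,\delta'/q'\}\le8\delta\delta'.$$

(ii) The map $A\mapsto Aq$ from $\T^d$ to $\T^m$ preserves Haar measure. Apply \eqref{eq:interval} to each interval $[-\delta_i,\delta_i]$.

(iii) The map $A\mapsto(Aq,A^\tr y)$ sends Haar measure on $\T^d$ to Haar measure on a closed subgroup $H\subset\T^{m+n}$. A pair $(a,b)\in\Z^m\times\Z^n$ annihilates $H$ if and only if $aq^\tr+yb^\tr=0$. This means that $(a,b)$ is an integer multiple of $e:=(y,-q)/h(y)$. Hence $H=\{\xi:e\cdot\xi=0\}$.

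Suppose that $e_k\ne0$. Under Haar measure on $H$, the coordinates other than $\xi_k$ are independent and uniform. Given these coordinates, $\xi_k$ is uniform on $|e_k|$ equally spaced points. So a box with half-sides $\beta_1,\dots,\beta_{m+n}$ has measure $\ll\Pi(\beta)\big(1+1/(|e_k|\beta_k)\big)$. Take $\beta=(\delta,\eta)$ and choose $k$ to maximise $|e_k|\beta_k$.
\end{proof}

For the rest of this section, fix $z=(s,t)\in P$ with $\min s>0$. Let $Q_X$ be the set of vectors $q$ whose entries are pairwise distinct primes with $X^{s_j}\le q_j\le2X^{s_j}$. We only consider $X\ge X_0(z)$, so that $\#Q_X\gg X^{|s|}(\log X)^{-n}$ by the Prime Number Theorem. Put $\delta_i:=X^{-t_i}/4$ and
$$f_q:=\frac{\chi_{R(q,\delta)}}{\Pi(2\delta)},\qquad F_{z,X}:=\frac1{\#Q_X}\sum_{q\in Q_X}f_q,$$
where $\chi$ denotes a characteristic function. We first show that $F_{z,X}$ is well spread.

\begin{prop}\label{prop:spread}
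For every Riemann integrable function $g$ on $K$, one has $\int gF_{z,X}\to\int g$ as $X\to\infty$. Moreover, uniformly in $X$ and $l$,
$$\sum_{B\in\mathcal B_l}\Big(\int_BF_{z,X}\Big)^2\ll_z l^n\,2^{-l(d-c(z))}.$$
\end{prop}

\begin{proof}
Let $\sigma:=\max s=s_{j_0}$, and freeze all the columns of $A$ except the $j_0$-th. On the resulting fibre, $f_q$ is a product of $m$ functions of one variable, each of mean $1$ and period $1/q_{j_0}\le X^{-\sigma}$. Hence $\int_Bf_q\to\Leb(B)$ for every fixed dyadic cube $B$, uniformly in $q\in Q_X$. The first claim follows by squeezing $g$ between step functions.

Let $B\in\mathcal B_l$ and $\rho:=2^{-l}$. If $\rho\ge X^{-\sigma}$, then \eqref{eq:interval}, applied on the fibres, gives $\int_Bf_q\ll\rho^d$, and the second claim follows. Otherwise write $\rho=X^{-\sigma-r}$ with $r>0$, and put $\delta_i':=X^{-\min\{t_i,r\}}$. Now \eqref{eq:interval} gives
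$$\int_Bf_q\ll\rho^d\prod_i\min\{1/\delta_i,X^r\}\ll\frac{\rho^d}{\Pi(\delta')}.$$
The integral vanishes unless $B$ is contained in $R'_q:=R(q,(2n+1)\delta')$. Therefore
$$\sum_{B\in\mathcal B_l}\Big(\int_BF_{z,X}\Big)^2\ll\frac{\rho^d}{(\#Q_X\,\Pi(\delta'))^2}\sum_{q,q'\in Q_X}\Leb(R'_q\cap R'_{q'})\ll\rho^d\Big(1+\frac1{\#Q_X\,\Pi(\delta')}\Big).$$
Here we used Lemma \ref{lem:overlap}(i) for $q\ne q'$; no element of $Q_X$ is an integer multiple of another. Finally,
$$\frac1{\#Q_X\,\Pi(\delta')}\ll(\log X)^nX^{\sum_i\min\{t_i,r\}-|s|}\le(\log X)^n\rho^{-c(z)},$$
and $\log X\ll l$ because $X^\sigma\le2^l$.
\end{proof}

The next proposition is the key step. It says that one prescribed approximation has no consequences other than those given by $\to$ and $\leadsto$. It is essential that no relation between $X$ and $Y$ is assumed.

\begin{prop}\label{prop:key}
Let $(D,D^*)$ be generated by $(\{z\},\emptyset)$. For each $z'\in P\setminus D$ there is $\varepsilon>0$ such that
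$$\sup_X\int_{U(z',Y)}F_{z,X}\ll_{z'}(\log Y)^m\,Y^{-\varepsilon}\qquad(Y\ge2).$$
The same holds for $U^*(z',Y)$ when $z'\in P^*\setminus D^*$.
\end{prop}

\begin{proof}
It suffices to prove the bounds for each measure $\nu:=f_q\Leb$ with $q\in Q_X$. Put $(\bar s,\bar t):=\theta z$, where $\theta:=\log X/\log Y$. Then
$$Y^{\bar s_j}\le q_j\le2Y^{\bar s_j},\qquad\delta_i=Y^{-\bar t_i}/4.$$
Neither $\varepsilon$ nor the implied constants below will depend on $\theta$.

\emph{The case $z'=(s',t')\in P\setminus D$.} As $D$ is closed, there is $\varepsilon>0$ such that
$$z'_\varepsilon:=(s'+\varepsilon\one,(t'-\varepsilon\one)_+)\notin D.$$
In particular $z'_\varepsilon$ lies outside the Dirichlet cone, which gives $|t'|>|s'|+2\varepsilon$. The set $U(z',Y)$ is covered by the sets $R(q',\delta')$ with $|q_j'|\le Y^{s_j'}$ and $\delta'_i:=Y^{-t_i'}$. By Lemma \ref{lem:overlap}(i), the vectors $q'\notin\Z q$ contribute $\ll Y^{|s'|-|t'|}\le Y^{-\varepsilon}$ to its $\nu$-measure.

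Split the remaining vectors $q'=kq$ into $O(\log Y)$ non-empty classes $Y^\kappa\le|k|<2Y^\kappa$, with $\kappa\ge0$. For each class we have $s'\ge\bar s+\kappa\one$. By Lemma \ref{lem:overlap}(ii), the class contributes
$$\ll Y^{\kappa-|u|},\qquad\text{where}\quad u_i:=\big(t'_i-(\bar t_i-\kappa)_+\big)_+.$$
Suppose that $|u|\le\kappa+\varepsilon$. The sum $\sum_i(u_i-\varepsilon)_+$ either vanishes or is at most $|u|-\varepsilon$, so it is at most $\kappa$. This says that $(\bar s,\bar t)\to z'_\varepsilon$, a contradiction. Hence each class contributes $\ll Y^{-\varepsilon}$.

\emph{The case $z'=(a',b')\in P^*\setminus D^*$.} Choose $\varepsilon>0$ such that
$$z'_\varepsilon:=(a'+\varepsilon\one,(b'-\varepsilon\one)_+)\notin D^*.$$
As before, $|b'|>|a'|+2\varepsilon$. The set $U^*(z',Y)$ is covered by the sets $R^*(y,\eta)$ with $y\neq0$, $|y_i|\le Y^{a_i'}$ and $\eta_j:=Y^{-b_j'}$. Split the vectors $y$ into $O((\log Y)^m)$ non-empty classes, according to their support $I\ne\emptyset$ and to the ranges $Y^{a_i}\le|y_i|<2Y^{a_i}$ for $i\in I$. Setting $a_i:=0$ for $i\notin I$, we have $0\le a\le a'$.

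In each class, $\sum_yh(y)\ll Y^{|a|}$. Indeed, if $n\ge2$ then $h(y)=1$. If $n=1$, then $h(y)\in\{1,q\}$, and the value $q$ occurs for $O(Y^{|a|}/q)$ vectors of the class. Put
$$\lambda:=\min\Big\{\min_{i\in I}(\bar t_i-a_i),\ \min_j(b_j'-\bar s_j)\Big\}.$$
Then $\Delta\gg Y^{-\lambda}$ in Lemma \ref{lem:overlap}(iii), so the class contributes $\ll Y^{|a|-|b'|}(1+Y^\lambda)$. It remains to show that $\lambda\le|b'|-|a|-\varepsilon$.

Suppose not. Then $\lambda':=\lambda-\varepsilon$ lies in $[0,\max\bar t\,]$. We have $b_j'-\varepsilon\ge\bar s_j+\lambda'$ for all $j$, and $\bar t_i-\lambda'\ge a_i+\varepsilon$ for $i\in I$. Consequently,
\begin{align*}
\sum_j\max\{(b_j'-\varepsilon)_+,\ \bar s_j+\lambda'\}&=|b'|-n\varepsilon<\lambda+|a|\le\lambda'+\sum_{i\in I}(a_i+\varepsilon)\\
&\le\lambda'+\sum_i\min\{a_i'+\varepsilon,\ (\bar t_i-\lambda')_+\}.
\end{align*}
This says that $(\bar s,\bar t)\leadsto z'_\varepsilon$, a contradiction.
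\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The following lemma combines countably many of the families built in Section \ref{sec:one}.

\begin{lem}\label{lem:glue}
Let $\alpha<\beta\le d$ be real numbers. For each $k\ge1$, let $(F_{k,X})_X$ be a family of non-negative Riemann integrable functions on $K$, indexed by all large $X$. Let $U_{p,l}$, for $p,l\ge1$, be relatively open, Jordan measurable subsets of $K$. Assume that, for all $k$ and $p$,
\begin{enumerate}
\item[(a)] $\int gF_{k,X}\to\int g$ as $X\to\infty$, for every Riemann integrable $g$;
\item[(b)] $\sup_X\sum_{B\in\mathcal B_l}(\int_BF_{k,X})^2\ll_k2^{-\beta l}$;
\item[(c)] $\sum_l\sup_X\int_{U_{p,l}}F_{k,X}<\infty$.
\end{enumerate}
Then there are numbers $X_k\ge k$ and a Borel probability measure $\mu$ on $K$ with the following properties. Balls of radius $\rho\le1$ have measure $O(\rho^\alpha)$. Almost every point lies in the closed support of $F_{k,X_k}$ for every $k$. For each $p$, almost every point lies in only finitely many of the sets $U_{p,l}$.
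\end{lem}

\begin{proof}
Fix $\beta_1\in(\alpha,\beta)$ and put $\varepsilon_k:=2^{-k-3}$. Let $M_0:=2^d$ and $M_k:=M_{k-1}(1+\varepsilon_k)/(1-3\varepsilon_k)$; this sequence is bounded. We construct Riemann integrable probability densities $g_k$ on $K$ and numbers $N_k$ such that
\begin{equation}\label{eq:induction}
g_k\le N_k\qquad\text{and}\qquad\int_Bg_k\le M_k2^{-\alpha l}\quad\text{for all }l\ge2,\ B\in\mathcal B_l.
\end{equation}
We start from $g_0:=N_0:=2^d$ and $L_0:=0$. As soon as $N_{k-1}$ has been chosen, we use (c) to fix an integer $L_k>L_{k-1}$ with
\begin{equation}\label{eq:Lk}
N_{k-1}\sum_{p\le k}\ \sum_{l\ge L_k}\ \sup_X\int_{U_{p,l}}F_{k,X}\le\varepsilon_k.
\end{equation}

Suppose that $g_{k-1}$ is given. Call $B\in\mathcal B_l$ \emph{heavy} for $X$ if $\int_BF_{k,X}>2^{-\beta_1l}$. By (b), the integral of $F_{k,X}$ over the heavy cubes of generation $l$ is $\ll_k2^{-(\beta-\beta_1)l}$. We can therefore choose $l_k$, independently of $X$, so that its integral over all the heavy cubes of generations $l\ge l_k$ is at most $\varepsilon_k/N_{k-1}$. We also require that
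\begin{equation}\label{eq:lk}
2N_{k-1}2^{-\beta_1l}\le2^{-\alpha l}\qquad\text{for }l\ge l_k.
\end{equation}
By (a), we can then choose $X_k\ge k$ so that $F:=F_{k,X_k}$ satisfies the finitely many conditions
\begin{equation}\label{eq:Xk}
\int g_{k-1}F\ge1-\varepsilon_k,\qquad\int_Bg_{k-1}F\le(1+\varepsilon_k)M_{k-1}2^{-\alpha l}\quad(l<l_k,\ B\in\mathcal B_l).
\end{equation}
Put $N_k:=2N_{k-1}\sup F$. This fixes $L_{k+1}$.

Let $H$ be the union of the cubes of generations $l\ge l_k$ that are heavy for $X_k$, and of the sets $U_{p,l}$ with $p\le k$ and $L_k\le l<L_{k+1}$. There are only finitely many heavy cubes, since $F$ is bounded and $\beta_1<d$. So $H$ is Jordan measurable. By \eqref{eq:Lk}, \eqref{eq:Xk} and the choice of $l_k$,
$$Z:=\int_{K\setminus H}g_{k-1}F\ge1-3\varepsilon_k\ge\frac12.$$
Define $g_k:=Z^{-1}g_{k-1}F\chi_{K\setminus H}$. Clearly $g_k\le N_k$. For $l<l_k$, the second bound in \eqref{eq:induction} follows from \eqref{eq:Xk}. For $l\ge l_k$, the heavy cubes carry no mass, and the bound for the other cubes follows from \eqref{eq:lk}. This completes the induction.

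Let $\mu$ be a weak limit point of the measures $g_k\Leb$. The bound for balls follows from \eqref{eq:induction}. For $k'\ge k$, the density $g_{k'}$ vanishes outside the closed support of $F_{k,X_k}$. It also vanishes on $U_{p,l}$ if $p\le k$ and $L_k\le l<L_{k+1}$. All these sets on which it vanishes are open, so they are $\mu$-null. In particular $\mu(U_{p,l})=0$ for every $l\ge L_p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:real}]
Since $E\subset D$ and $E^*\subset D^*$, the upper bound for the dimension follows from Lemma \ref{lem:upper}, applied to $A$ and to $A^\tr$.

For the lower bound, choose countable dense subsets of $E$ and $E^*$. Let $(z_k)_{k\ge1}$ list the points $(s+\frac1N\one,t)$, where $(s,t)$ belongs to one of these subsets and $N$ is a positive integer. We arrange that each point occurs infinitely often, and we keep track of whether it belongs to $P$ or to $P^*$. Increasing $s$ does not increase $c$, and it makes the conditions \eqref{eq:mult} and \eqref{eq:transf} harder to satisfy. Hence $c(z_k)\le\gamma$, and the pair generated by $z_k$ is contained in $(D,D^*)$.

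Put $F_{k,X}(A):=F_{z_k,X}(A)$ if $z_k\in P$, and $F_{k,X}(A):=F_{z_k,X}(A^\tr)$ if $z_k\in P^*$. Let $(z_p')$ list the rational points of $P\setminus D$ and of $P^*\setminus D^*$. Accordingly, let $U_{p,l}$ be $K\cap U(z'_p,2^l)$ or $K\cap U^*(z_p',2^l)$. If there are no such points, take $U_{p,l}:=\emptyset$. All the sets involved are bounded by finitely many hyperplanes, so the regularity assumptions of Lemma \ref{lem:glue} hold.

Let $\alpha<\beta<d-\gamma$; these numbers may be negative. Conditions (a) and (b) hold by Proposition \ref{prop:spread}, and (c) holds by Proposition \ref{prop:key}. Let $\mu$ be the measure provided by Lemma \ref{lem:glue}, and let $A$ be a $\mu$-typical matrix.

The matrix $A$ lies in the support of every $F_{k,X_k}$, and $X_k\to\infty$. As each point of the list occurs infinitely often, every $z_k$ belongs to $C(A)$ or to $C(A^\tr)$, as appropriate. These cones are closed, so $E\subset C(A)$ and $E^*\subset C(A^\tr)$. By Lemma \ref{lem:nec}, we get $D\subset C(A)$ and $D^*\subset C(A^\tr)$.

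If one of these inclusions were strict, Lemma \ref{lem:discrete} would give an index $p$ with $A\in U_{p,l}$ for infinitely many $l$. This is excluded. Thus $C(A)=D$ and $C(A^\tr)=D^*$ for $\mu$-almost every $A$. The set in question is therefore non-empty. By the mass distribution principle \cite[Chapter 4]{Fal14}, its dimension is at least $\alpha$. Letting $\alpha\to d-\gamma$ proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\section{Proof of Theorems \ref{thm:mult}, \ref{thm:sub} and \ref{thm:form}}\label{sec:appl}

In each case we apply Proposition \ref{prop:real} with $E^*=\emptyset$. To show that $D$ lies in a given closed cone, it suffices to check that this cone contains the Dirichlet cone and every $z'$ such that $z\to z'$ for some $z\in E$. Note that \eqref{eq:mult} implies
\begin{equation}\label{eq:sums}
|t'|\le|t|+\kappa,\qquad|s'|\ge|s|+\kappa,\qquad\max s'\ge\max s+\kappa.
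\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
\emph{Necessity and the upper bound.} Let $\omega(A)=v$ and $\omega^\times(A)=w$. Then $(\one,v\one)\in C(A)$, and (A1) and \eqref{eq:dictionary} give $1\le mv/n\le w$. Moreover, $c(\one,v\one)=(mv-n)/(1+v)$. By \eqref{eq:dictionary} and compactness, $C(A)$ also contains a point $(s,t)$ with $|s|=1$ and $|t|=w$.

If $m=1$, then $(s,t)\to(\one,w)$ with $\kappa=0$, so that $w\le v$. If $n\ge2$, the choice $r=w$ shows that $c(s,t)\ge(w-1)/(w+1)$.

Let $n=1$, and order the coordinates so that $t_1\le\dots\le t_m$. With $r:=t_j/j$ and $\kappa:=(j-1)r$, we have $(1,t)\to(1+\kappa,r\one)$. Hence $r\le v(1+(j-1)r)$, that is, $t_j\le\tau_j$. Summing over $j$ gives $w\le\tau_1+\dots+\tau_m$. Furthermore, for $0\le j\le m$,
$$t_1+\dots+t_j\ge(w-\tau_{j+1}-\dots-\tau_m)_+=t_1^w+\dots+t_j^w.$$
It follows that, for every $r>0$,
$$\sum_i\min\{t_i,r\}=\min_{0\le j\le m}\big(t_1+\dots+t_j+(m-j)r\big)\ge\sum_i\min\{t_i^w,r\}.$$
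Thus $c(s,t)\ge c_w$ in all cases, and Lemma \ref{lem:upper} gives the upper bound for the dimension.

\emph{Existence and the lower bound.} Let $v$ and $w$ satisfy the stated conditions. Put $e_1:=(1,0,\dots,0)\in\R^n$, and for $n\ge2$ put $t^w:=(w,0,\dots,0)\in\R^m$. In all cases $|t^w|=w$ and $c(e_1,t^w)=c_w$. Take $E:=\{(\one,v\one),(e_1,t^w)\}$. By Proposition \ref{prop:real} and \eqref{eq:dictionary}, it suffices to prove that every $(s',t')\in D$ satisfies
$$|t'|\le w|s'|\qquad\text{and}\qquad\min t'\le v\max s'.$$
Both inequalities hold on the Dirichlet cone. The first holds on $E$, and hence on $D$ by \eqref{eq:sums}, since $w\ge1$. We turn to the second.

If $(\one,v\one)\to(s',t')$, then \eqref{eq:sums} gives $\min t'\le v+\kappa/m\le v(1+\kappa)\le v\max s'$. Now let $(e_1,t^w)\to(s',t')$. We must again show that $\min t'\le r:=v(1+\kappa)$. If $m=1$, then $t'\le w+\kappa\le r$. If $m,n\ge2$, then $t_2'+\dots+t_m'\le\kappa$, and so
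$$\min t'\le\frac\kappa{m-1}\le\frac{n\kappa}m\le r.$$

Finally, let $n=1$ and suppose that $\min t'>r$. Since $mr>\kappa$, there is $1\le j\le m$ with $(j-1)r\le\kappa<jr$. Then $r\ge v+(j-1)vr$, so that $(j-1)v<1$ and $\tau_i\le ir$ for all $i\le j$. It follows that $t_i^w\le\kappa$ for $i<j$, and that $(t_j^w-\kappa)_+\le jr-\kappa$. Therefore
$$\sum_{i\le j}\big(t_i'-(t_i^w-\kappa)_+\big)>jr-(jr-\kappa)=\kappa,$$
which contradicts \eqref{eq:mult}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Let $\one_S\in\{0,1\}^m$ be the indicator vector of $S$, so that $\omega(x_S)=\omega_{1,\one_S}(x)$. The conditions $v_S\ge v_T\ge1/\#T$ are clearly necessary. Let $k:=\#(T\setminus S)$ and $r:=v_S/(k+1)$. With $\kappa=kr$ we have $(1,v_S\one_S)\to(1+kr,r\one_T)$. Hence $1/v_T\le k+(k+1)/v_S$, which is the remaining condition.

Conversely, assume these conditions and take $E:=\{(1,v_S\one_S):S\ne\emptyset\}$. We have $c(1,v_S\one_S)=(v_S\,\#S-1)/(1+v_S)$. It remains to show that $r:=\min_{i\in T}t_i'$ satisfies $r\le v_Ts'$ on $D$, for every $T\neq\emptyset$. This is true on the Dirichlet cone.

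Let $(1,v_S\one_S)\to(s',t')$, with $r>0$. If $S\cap T=\emptyset$ or $\kappa\ge v_S$, then $r\,\#T\le\kappa\le s'$ and we are done. Otherwise, put $k:=\#(T\setminus S)$. By \eqref{eq:mult},
$$kr+(r-v_S+\kappa)_+\le\kappa.$$
So $kr\le\kappa$ and $(k+1)r\le v_S\le v_{S\cap T}$. We conclude that
\[
\frac{s'}r\ge\frac1r+k\ge\frac{k+1}{v_{S\cap T}}+k\ge\frac1{v_T}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:form}]
For $s,u\in\Sigma$ and $\theta:=\max_ju_j/s_j$, we have $(u,f(u))\to(\theta s,f(u))$ with $\kappa=0$. This proves necessity.

Conversely, take $E:=\{(u,f(u)):u\in\Sigma\}$, and note that $c(u,f(u))=(f(u)-1)/(f(u)+\max u)$. Fix $s\in\Sigma$. We must show that $t'\le f(s)\max_js_j'/s_j$ on $D$. This holds on the Dirichlet cone, because $|s'|\le\max_js'_j/s_j$. If $(u,f(u))\to(s',t')$, then
$$t'\le(f(u)-\kappa)_++\kappa=\max\{f(u),\kappa\}.$$
Since $s'\ge u+\kappa\one$, both $f(u)$ and $\kappa$ are at most $f(s)\max_js'_j/s_j$.
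\end{proof}

It remains to justify Remark \ref{rmk:semi}. If an exponent of the family takes a finite value $v$ at $A$, then the relevant cone contains a witness to this value. For $\omega_{s,t}$ the witness is $(s,vt)$, and for $\omega^\times$ it is a point $(s,t)$ with $|s|=1$ and $|t|=v$. The pair generated by the witnesses contains them and is contained in $(C(A),C(A^\tr))$. It therefore gives the same values through \eqref{eq:dictionary}. Conversely, every generated pair comes from a matrix, by Proposition \ref{prop:real}. So a tuple of finite values is attained if and only if it admits witnesses whose generated pair returns that tuple. This is a first-order condition over the ordered field $\R$, and the Tarski--Seidenberg theorem applies.

\end{document}
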